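\documentclass[11pt,a4paper,leqno]{article}
\usepackage[margin=27mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\bY}{\overline Y}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\sgn}{sgn}
\setlist[itemize]{leftmargin=*,topsep=3pt,itemsep=2pt}
\setlist[enumerate]{leftmargin=*,topsep=3pt,itemsep=3pt}
\title{Entropy and order of parallel hard cubes\\[2pt] near close packing}
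\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We determine the high-density behaviour of the gas of parallel hard cubes in
$\R^d$, for every $d\ge2$. At volume $(1+\eps)^d$ per unit cube, the entropy
per cube in the thermodynamic limit is $d\log\eps+d$ minus a term of exact
order $\sqrt\eps$. In three dimensions the entropy constant is therefore $3$,
whereas simulations had suggested $2.21$, and the free-volume equation of
state does not hold up to a bounded error. We also identify which of the
infinitely many cube tilings the gas selects. As the pressure $p$ diverges,
every translation-invariant Gibbs measure converges to a uniformly shifted
simple cubic lattice, and the rescaled gaps become independent exponential
variables. At finite pressure the lattice is tilted against the axes of the
cubes by an angle of order $p^{-3/4}$, with a locally constant sense of
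rotation in each coordinate plane. The tilt balances the entropic repulsion
between rows of cubes against the volume of the holes that it opens.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction and main results}\label{sec:introduction}

Consider unit cubes in $\R^d$, $d\ge2$, whose edges are parallel to the
coordinate axes and whose only interaction is that they may not overlap. This
article is about the regime in which they almost fill space. For most hard
particles one expects the system to vibrate around an isolated densest
packing. Cubes have no such packing. In the cubic tiling every row and every
layer can slide, and from dimension eight on there are tilings in which no two
cubes share a facet \cite{LagariasShor1992,Mackey2002}. All tilings have the
same density, and their relative weight is decided by the constant term in the
entropy. Thus the two classical questions about the dense gas, the value of
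this constant and the choice between crystalline and columnar arrangements,
are tied to each other.

We answer both in every dimension. Theorems~\ref{thm:pressure}
and~\ref{thm:entropy} show that the entropy constant equals that of $d$
independent gases of hard rods, and they give the order of the next term.
Theorem~\ref{thm:structure} shows that the simple cubic tiling is selected,
and that the gas approaches it through slightly rotated lattices. The rotation
removes almost all collisions between diagonal neighbours, which is why the
constant can be computed exactly.

\paragraph{Background.}
For $d=1$ the model is the gas of hard rods solved by Tonks \cite{Tonks1936}.
Its entropy per rod at length $1+\eps$ is $\log\eps+1$, and its gaps are
independent and exponential. In higher dimensions, parallel cubes have served
as a test case for theories of freezing since Zwanzig's computation of virial
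coefficients \cite{Zwanzig1956}. Hoover \cite{Hoover1965} studied their
high-density limit in connection with the free-volume theory. That theory
predicts a leading entropy $d\log\eps$, and the value $(1-\rho^{1/d})^{-1}$
for the compressibility factor $p/\rho$ at density $\rho$. For hard-particle
solids, the customary refinement of this prediction is an expansion
\begin{equation}\label{eq:classical}
 s=d\log\eps+C_d+O(\eps)
\end{equation}
of the entropy per particle; see Stillinger, Salsburg and Kornegay
\cite{SSK1965} for disks.

For squares, the constant in \eqref{eq:classical} was estimated by cell-cluster
expansions and by simulation around 1970 \cite{BRSB1970,ReeRee1972}. Hoover,
Hoover and Bannerman \cite{HHB2009} returned to the problem with molecular
dynamics. In our normalization they found $C_2\approx1.66$ and
$C_3\approx2.21$, and they concluded that the free-volume compressibility
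factor is correct up to a bounded error near close packing. They also record
the rigorous lower bound $s\ge d\log\eps+1$, which comes from confining the
cubes to columns and applying Tonks' formula in each column.

The selection problem has been examined by simulation and by density
functional theory. Jagla \cite{Jagla1998} observed a continuous transition to
a simple cubic crystal in three dimensions. Groh and Mulder
\cite{GrohMulder2001} compared this crystal with the columnar phase and found
the latter metastable. Belli, Dijkstra and van Roij \cite{BDvR2012} reached
the same conclusion for columnar and layered phases by minimizing an
approximate functional.

The rigorous literature on such models mostly concerns particles on a lattice.
Jauslin and Lebowitz \cite{JauslinLebowitz2018} proved crystallization for a
class of tiles that cannot slide. For $2\times2$ squares on $\Z^2$, which can,
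Hadas and Peled \cite{HadasPeled2022} proved columnar order at high activity.
Their phases are perturbations of independent one-dimensional systems running
in a single direction. We also compare with one-dimensional systems, but in the
continuum the comparison is sharp in all $d$ directions at once.

\subsection{Setting and the entropy near close packing}\label{sec:setting}

We represent a cube by its upper corner and write $Q(x)=x+(-1,0]^d$. A set
$\omega\subset\R^d$ is a \emph{packing} if the cubes $Q(x)$, $x\in\omega$, are
disjoint, that is, if $\|x-y\|_\infty\ge1$ for distinct $x,y\in\omega$. For an
integer $L$ let $\Lambda_L=[0,L)^d$, and define
\[
 Z_{L,N}=\frac1{N!}\int_{\Lambda_L^N}
   \prod_{a<b}\mathbf 1\{\|x^a-x^b\|_\infty\ge1\}\dd x^1\cdots\dd x^N,
 \qquad \Xi_L(z)=\sum_{N\ge0}z^NZ_{L,N}.
\]
The pressure at activity $z>0$ and the entropy per cube at specific volume
$v>1$ are
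\begin{equation}\label{eq:limits}
 p=p(z)=\lim_{L\to\infty}\frac{\log\Xi_L(z)}{L^d},\qquad
 s(v)=\lim_{L\to\infty,\ L^d/N\to v}\frac{\log Z_{L,N}}N.
\end{equation}
Close packing corresponds to $z\to\infty$, or equivalently $p\to\infty$. For
hard rods one has $\log z=p+\log p$, so we measure the activity by
\begin{equation}\label{eq:Delta}
 \Delta=\Delta(z)=\log z-p-d\log p.
\end{equation}

\paragraph{Heuristics.}
Start from the cubic tiling. If a cube could only collide with the $2d$ cubes
facing it, the $i$-th coordinates in each row of direction $e_i$ would form a
Tonks gas with gaps of order $1/p$. All these gases would be independent, and
$\Delta$ would be negligible. Collisions between diagonal neighbours spoil this
picture. They can be made rare by rotating the lattice, but not the cubes,
through an angle $g/p$ with $g$ large. In a coordinate plane, four neighbouring
cubes then form a pinwheel around a small hole. Two costs remain.
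\begin{itemize}
\item \emph{Entropic repulsion.} In units of $1/p$, the offset between two
adjacent rows performs a random walk along them. It is typically of size $g$
and must keep its sign. Keeping a walk on one side of a wall at mean distance
$g$ costs about $g^{-2}$ per step; see \cite{Fisher1984}.
\item \emph{Lost volume.} Each hole has cross-section about $(g/p)^2$, and
empty volume is charged at the rate $p$. This costs about $g^2/p$ per cube.
\end{itemize}
The sum is smallest when $g$ is of order $p^{1/4}$, and it is then of order
$p^{-1/2}$. Our first theorem shows that this is the true order.

\begin{theorem}[Pressure]\label{thm:pressure}
For every $d\ge2$ there are constants $0<c<C<\infty$ such that, for all large
$z$,
\begin{equation}\label{eq:pressure}
 \frac c{\sqrt p}\le\log z-p-d\log p\le\frac C{\sqrt p}.
\end{equation}
\end{theorem}

In the canonical ensemble the result reads as follows.

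\begin{theorem}[Entropy constant]\label{thm:entropy}
For every $d\ge2$ there are constants $0<c<C<\infty$ such that, for all small
$\eps>0$,
\begin{equation}\label{eq:entropy}
 c\sqrt\eps\le d\log\eps+d-s\bigl((1+\eps)^d\bigr)\le C\sqrt\eps.
\end{equation}
\end{theorem}

\begin{remark}[Comparison with the predictions]\label{rem:comparison}
Theorem~\ref{thm:entropy} gives $C_d=d$ and shows that the error term in
\eqref{eq:classical} is wrong for cubes. It does not contradict the data of
\cite{HHB2009}, only their extrapolation: the constants there were read off at
densities near $0.8$ and $0.7$, where $\sqrt\eps$ is still about $0.35$.
Further, let $r(\eps)$ be the middle term of \eqref{eq:entropy}, and write
$v=1/\rho=(1+\eps)^d$. As $s$ is concave, $r$ is locally Lipschitz, and almost
everywhere
\[
 r'(\eps)=\frac d{1+\eps}\left(\frac1{1-\rho^{1/d}}-v\,s'(v)\right).
\]
Here $vs'(v)$ is the compressibility factor. Since $r(0+)=0$ and
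$r(\eps)\ge c\sqrt\eps$, its deviation from the free-volume value is not
$o(\eps^{-1/2})$. In particular, the deviation is unbounded.
\end{remark}

\subsection{The structure of the dense gas}\label{sec:structure-statement}

A \emph{Gibbs measure} at activity $z$ is the law of a random packing $\omega$
with the following property: for every bounded Borel set $\Lambda$, given
$\omega\setminus\Lambda$, the set $\omega\cap\Lambda$ is a Poisson process of
intensity $z$ in $\Lambda$ conditioned on $\omega$ being a packing. We write
$\cG_z$ for the set of Gibbs measures that are invariant under all
translations of $\R^d$.

Every cube contains exactly one point of $\Z^d$. As is customary in the theory
of cube tilings, we use this point as its label. A site $n\in\Z^d$ is
\emph{occupied} if $n\in Q(x)$ for some $x\in\omega$, and we then put
$\theta(n)=x-n\in[0,1)^d$. Otherwise it is \emph{vacant}. For $i\ne j$ we
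define the \emph{gaps} and the \emph{offsets}
\begin{equation}\label{eq:gaps}
 \gamma_i(n)=\theta_i(n+e_i)-\theta_i(n),\qquad
 g_{ij}(n)=\theta_i(n+e_j)-\theta_i(n),
\end{equation}
with the value $0$ if one of the two sites involved is vacant. The hard-core
condition forces $\gamma_i(n)\ge0$. We put $\sigma_{ij}(n)=\sgn g_{ij}(n)$. A
\emph{link} is a pair $(n,i)$, viewed as the edge from $n$ to $n+e_i$. For a
rectangular box $R\subset\Z^d$, we write $I(R)$ for the set of links with both
ends in $R$.

\begin{theorem}[Selection of a tilted cubic lattice]\label{thm:structure}
Let $d\ge2$, let $z\to\infty$ along any sequence, and choose any
$\mu_z\in\cG_z$. The following hold under $\mu_z$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The packing $\omega$ converges in law, in the vague topology, to
$\Z^d+U$, where $U$ is uniform on $[0,1)^d$.
\item If $R=R_z$ is a box with $|R|=o(\sqrt p)$, the total variation distance
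between $(p\gamma_i(n))_{(n,i)\in I(R)}$ and a family of independent
exponential variables of mean one tends to zero.
\item For $i\ne j$, the offsets have exact order $p^{-3/4}$:
\[
 \lim_{K\to\infty}\liminf_{z\to\infty}
 \mu_z\bigl(K^{-1}\le p^{3/4}|g_{ij}(0)|\le K\bigr)=1.
\]
\item Let $i\ne j$, and let $m=m_z\in\Z^d$ satisfy $|m_i|+|m_j|=o(p/\log p)$
and $m_k=o(\sqrt p)$ for $k\notin\{i,j\}$. Then
\[
 \mu_z\bigl(\sigma_{ij}(m)=\sigma_{ij}(0)=-\sigma_{ji}(0)\ne0\bigr)
 \longrightarrow1.
\]
\end{enumerate}
\end{theorem}

Part (i) excludes columnar and layered tilings, and all others, as
high-activity limits. Parts (iii) and (iv) say that in each coordinate plane
the cubes form pinwheels, and that these turn the same way over distances that
diverge with the pressure.

\paragraph{Strategy of the proofs.}
The upper bound on $\Delta$ comes from an explicit family of packings
(Section~\ref{sec:construction}). We tilt $\Z^d$ by an antisymmetric matrix
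chosen so that every pair of diagonal neighbours is separated in at least one
coordinate. Each row then fluctuates as a Tonks gas confined to a tube.

For the lower bound we cannot assume that the packing resembles any given
tiling, and we make no attempt to classify tilings. We work with the labels in
$\Z^d$, for which the passage from positions to gaps is triangular whatever the
packing. Translation invariance identifies the mean truncated gap in direction
$e_i$ with the density of a thin empty layer above the $i$-th faces, up to a
small error. Layers in different directions are almost disjoint, so the $d$
directions have to share the empty volume. It follows that $\Delta$ bounds two
nonnegative quantities: the relative entropy of the gaps with respect to
independent exponentials, and $p$ times the density of the remaining holes
(Section~\ref{sec:inequality}).

These two quantities cannot both be very small (Section~\ref{sec:lower}). If
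the relative entropy is small, offsets move like free random walks over long
distances, so they are usually large. Two large offsets in a coordinate plane
force a pinwheel, and hence a hole. This gives the lower bound in
\eqref{eq:pressure}. Applied along lines, the same estimates give
Theorem~\ref{thm:structure}.

\subsection{Discussion and open problems}\label{sec:discussion}

Several natural questions remain.
\begin{enumerate}[label=(\arabic*)]
\item \emph{Long-range order.} Theorem~\ref{thm:structure} describes order on
diverging but finite scales. We do not prove that there are several Gibbs
measures at a fixed large activity. We expect the signs $\sigma_{ij}$ to
distinguish such measures. In dimension $d\ge3$, a contour argument would seem
to require the size of the optimal tilt, and not just its order.
\item \emph{The coefficient of the correction.} Does $\sqrt p\,\Delta$
converge? For $d=3$ the limit should be given by a variational problem for
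three planar arrays of non-crossing Brownian paths, coupled through the volume
of the holes and the constraints along the body diagonals.
\item \emph{Onset of the tilt.} Simulations at moderate density find an
untilted crystal. It would be interesting to know whether the tilt appears at a
second phase transition, and to locate it numerically.
\item \emph{Rotating cubes.} If the cubes may rotate, their angles contribute
to the entropy constant and the rows no longer decouple. We do not know whether
the simple cubic tiling is still selected.
\end{enumerate}

\subsection{Organization}
Section~\ref{sec:preliminaries} fixes notation and states the standard facts
that we use. Section~\ref{sec:construction} proves the upper bound in
Theorem~\ref{thm:pressure}, and Section~\ref{sec:inequality} proves the
entropy inequality for the gaps. Section~\ref{sec:lower} completes the proofs
of Theorems~\ref{thm:pressure} and~\ref{thm:entropy}.
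Theorem~\ref{thm:structure} is proved in Section~\ref{sec:structure}.

\section{Preliminaries}\label{sec:preliminaries}

\subsection{Notation and thermodynamic facts}\label{sec:notation}

The letters $c,C$ stand for positive constants that depend only on $d$ and need
not be the same at each occurrence. The activity is always assumed larger than
such a constant. We write $B_L=\Lambda_L\cap\Z^d$.

We use the following classical facts about hard-core gases
\cite[Chapter~3]{Ruelle1969}. The limits in \eqref{eq:limits} exist. The
pressure is positive, continuous and increasing in $z$, it tends to infinity
with $z$, and
\begin{equation}\label{eq:legendre}
 s(v)=\inf_{z>0}\{v\,p(z)-\log z\},\qquad v>1.
\end{equation}
Moreover, $\cG_z$ is nonempty for every $z$ \cite{Ruelle1970}.

For $\mu\in\cG_z$ we write $\E$ for its expectation and $\rho$ for its
intensity. Thus $\rho$ is also the probability that a given point is covered,
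and that a given site is occupied. A packing in $\Lambda_L$ is determined by
its set $O\subset B_L$ of occupied sites and by $(\theta(n))_{n\in O}$. In
these coordinates, the measure $\sum_N\frac1{N!}\dd x^1\cdots\dd x^N$ on
packings becomes counting measure for $O$ times Lebesgue measure for $\theta$.
We call it the \emph{reference measure}.

\begin{lemma}\label{lem:marginal}
Let $\mu\in\cG_z$ and $L\ge3$. The law of $\omega\cap\Lambda_L$ has density at
most $z^{|O|}/\Xi_{L-2}(z)$ with respect to the reference measure. Moreover,
\begin{equation}\label{eq:apriori}
 p\le\rho\log z+\log2.
\end{equation}
\end{lemma}

\begin{proof}
A packing in $[1,L-1)^d$ is compatible with every packing outside $\Lambda_L$.
Hence the partition function in $\Lambda_L$ is at least $\Xi_{L-2}(z)$ for
every boundary condition, which gives the density bound. Integrating it, we get
$\E z^{-|O|}\le2^{L^d}/\Xi_{L-2}(z)$. By Jensen's inequality the left side is
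at least $z^{-\rho L^d}$. Taking logarithms and letting $L\to\infty$ gives
\eqref{eq:apriori}.
\end{proof}

\subsection{Tight links, layers and holes}\label{sec:layers}

Throughout the proofs,
\begin{equation}\label{eq:eta}
 \eta=\frac{2\log p}p.
\end{equation}
This length is larger than a typical gap and much smaller than a typical
offset. A link $(n,i)$ is \emph{tight} if $n$ and $n+e_i$ are occupied and
$0\le\gamma_i(n)\le\eta$. We set
\[
 Y_i(n)=\begin{cases}p\gamma_i(n),&(n,i)\text{ tight},\\
                    \infty,&\text{otherwise},\end{cases}
 \qquad \bY_i(n)=\min\{Y_i(n),2\log p\}.
\]
We shall compare these variables with the probability measure
\begin{equation}\label{eq:nu}
 \nu(\mathrm dy)=\frac1{1+1/p}\Bigl(e^{-y}\dd y+\frac1p\,\delta_\infty(\mathrm dy)\Bigr)
 \quad\text{on }[0,\infty].
\end{equation}
Its total variation distance from the exponential law of mean one is at most
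$1/p$.

Let $V=\R^d\setminus\bigcup_{x\in\omega}Q(x)$ be the empty space. We split it
into $d$ \emph{layers} and a set of \emph{holes}:
\[
 V_i=\{y\in V:\ y-te_i\notin V\text{ for some }t\in(0,\eta]\},\qquad
 V_\circ=V\setminus\bigcup_{i=1}^dV_i.
\]
We write $h=\mu(0\in V_\circ)$ for the density of the holes. Directly from the
definition,
\begin{equation}\label{eq:layer}
 y\in V_i\quad\Longrightarrow\quad
 x_i<y_i\le x_i+\eta\ \text{ for some }x\in\omega\text{ with }\|x-y\|_\infty\le1.
\end{equation}
Let $F$ be a deterministic compact set of diameter at most $2$ on which the
$k$-th coordinate is constant. By \eqref{eq:layer}, $F$ can meet $V_k$ only if
$\omega$ has a point in a fixed set of volume at most $C\eta$. As $\rho\le1$,
\begin{equation}\label{eq:flat}
 \mu(F\cap V_k\ne\varnothing)\le C\eta.
\end{equation}

\subsection{Entropy and random-walk tools}\label{sec:tools}

For a random variable $X$ and a probability measure $\pi$, let $H(X\mid\pi)$ be
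the relative entropy of the law of $X$ with respect to $\pi$. We use four of
its standard properties \cite[Chapter~4]{BLM2013}. It decreases under passage
to marginals. It is superadditive when the second argument is a product:
$H((X,X')\mid\pi\otimes\pi')\ge H(X\mid\pi)+H(X'\mid\pi')$. By Pinsker's
inequality, the total variation distance between the two laws is at most
$\sqrt{H(X\mid\pi)/2}$. Finally, for bounded measurable $f$,
\begin{equation}\label{eq:duality}
 \E f(X)\le H(X\mid\pi)+\log\int e^f\dd\pi.
\end{equation}

\begin{lemma}\label{lem:walk}
Let $\xi_1,\xi_1',\xi_2,\xi_2',\dots$ be independent exponential variables of
mean one, and let $k\ge1$. The density of $\sum_{r\le k}(\xi_r-\xi_r')$ is at
most $C/\sqrt k$. Moreover, with $W_t=\sum_{r\le t}(\xi_r-1)$, for all large
$b$,
\begin{equation}\label{eq:tube}
 \Pp\Bigl(\max_{t\le k}|W_t|\le b\Bigr)\ge\exp\{-C(1+k/b^2)\}.
\end{equation}
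\end{lemma}

\begin{proof}
The first sum has characteristic function $(1+u^2)^{-k}$, whose integral is at
most $C/\sqrt k$. For \eqref{eq:tube}, cut time into blocks of $\lceil
b^2\rceil$ steps. In each block, ask the walk to stay within $b/2$ of its
starting point, and to have total increment at most $0$ if it starts in
$[0,\infty)$ and at least $0$ otherwise. By Donsker's theorem, this has
conditional probability at least $c$. On these events every block starts in
$[-b/2,b/2]$ and the walk stays in $[-b,b]$.
\end{proof}

\section{A tilted crystal}\label{sec:construction}

In this section we prove the upper bound in Theorem~\ref{thm:pressure}. We
first choose the direction of the tilt. Call $w\in\{-1,0,1\}^d$ a
\emph{diagonal} if it has at least two nonzero entries.

\begin{lemma}\label{lem:matrix}
Let $S$ be the antisymmetric $d\times d$ matrix with $S_{ij}=2^j$ for $i<j$.
For every diagonal $w$ there is an index $i$ with $w_i(Sw)_i\ge1$.
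\end{lemma}

\begin{proof}
The integers $w_i(Sw)_i$ add up to zero, because $S$ is antisymmetric. If $i$
is the first index with $w_i\ne0$, then $(Sw)_i=\sum_{j>i}2^jw_j$ is a
nonempty signed sum of distinct powers of two, so it does not vanish. Thus the
integers are not all zero, and one of them is positive.
\end{proof}

\begin{proposition}\label{prop:upper}
For all large $z$, $\Delta\le Cp^{-1/2}$.
\end{proposition}

\begin{proof}
Put $\eps=1/p$, $\tau=p^{-3/4}$ and $A=(1+\eps)\,\mathrm{Id}+\tau S$. Since $S$
has trace zero,
\begin{equation}\label{eq:det}
 \det A=(1+\eps)^d+O(\tau^2)=1+\frac dp+O(p^{-3/2}).
\end{equation}
Let $J_L=\{n\in\Z^d:An\in[1,L-1]^d\}$, so that $|J_L|\sim L^d/\det A$ as
$L\to\infty$. We place cubes at $x(n)=An+u(n)$, $n\in J_L$, subject to
\begin{equation}\label{eq:admissible}
 |u_i(n)|\le\frac\tau2,\qquad u_i(n+e_i)-u_i(n)\ge-\eps,
\end{equation}
the second condition being imposed when $n$ and $n+e_i$ both lie in $J_L$.

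\smallskip
\noindent\emph{These are packings.} Let $n$ and $n+w$ be distinct points of
$J_L$. If $w=\pm e_i$, the $i$-th coordinates of $x(n)$ and $x(n+w)$ differ by
at least one, by \eqref{eq:admissible} and $S_{ii}=0$. If $w$ is a diagonal and
$i$ is given by Lemma~\ref{lem:matrix}, then
\[
 w_i\bigl(x_i(n+w)-x_i(n)\bigr)\ge1+\eps+\tau-\tau\ge1.
\]
If $\|w\|_\infty\ge2$, then $\|x(n+w)-x(n)\|_\infty\ge2(1-C\tau)-\tau\ge1$. So
we obtain a packing in $\Lambda_L$. The boxes $An+[-\tau/2,\tau/2]^d$ are
disjoint, so different $u$ give different packings. Hence $Z_{L,|J_L|}$ is at
least the volume of the set \eqref{eq:admissible}.

\smallskip
\noindent\emph{One row.} The conditions \eqref{eq:admissible} factor over the
directions $i$ and the lattice lines parallel to $e_i$. By convexity, such a
line meets $J_L$ in an interval. Let $\Omega_k$ be the volume of the factor
belonging to an interval of $k$ sites, with variables $u^1,\dots,u^k$. Restrict
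to $|u^1|\le\tau/4$ and substitute
\[
 u^{t+1}=u^1+\eps W_t,\qquad W_t=\sum_{r\le t}(\xi_r-1),\qquad 1\le t<k.
\]
The Jacobian is $\eps^{k-1}$. The conditions \eqref{eq:admissible} hold if all
$\xi_r\ge0$ and all $|W_t|\le b$, where $b=\tau/(4\eps)=p^{1/4}/4$. On this
set, the joint density $\exp\{-\sum_r\xi_r\}$ of $k-1$ independent exponentials
is at most $e^{-(k-1)+b}$. By \eqref{eq:tube},
\[
 \Omega_k\ge\frac\tau2\,\eps^{k-1}e^{k-1-b}\,e^{-C(1+k/b^2)}
 \ge c_p\Bigl(\frac ep\,e^{-C/\sqrt p}\Bigr)^k,
\]
where $c_p\in(0,1)$ depends on $p$ but not on $k$.

\smallskip
\noindent\emph{The pressure.} There are $O(L^{d-1})$ nonempty rows, and every
site of $J_L$ lies in $d$ of them. Therefore
\[
 \log\Xi_L(z)\ge|J_L|\bigl(\log z+d-d\log p-Cp^{-1/2}\bigr)
   -O(L^{d-1})\log(1/c_p).
\]
Letting $L\to\infty$ gives $p\det A\ge\log z+d-d\log p-Cp^{-1/2}$. By
\eqref{eq:det}, the left side is $p+d+O(p^{-1/2})$.
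\end{proof}

\section{An entropy inequality for the gaps}\label{sec:inequality}

In this section and the next we fix $\mu\in\cG_z$; no constant depends on this
choice. By \eqref{eq:apriori}, we have $\log z\ge p-\log2$ and
$(1-\rho)\log z\le d\log p+\Delta+\log2$. With Proposition~\ref{prop:upper},
this yields
\begin{equation}\label{eq:vacancy}
 1-\rho\le\frac{C\log p}p.
\end{equation}
Define the relative entropy per site of the gaps by
\[
 \mathsf H=\limsup_{L\to\infty}\frac1{L^d}
 H\bigl(Y_{I(B_L)}\,\big|\,\nu^{\otimes I(B_L)}\bigr),
\]
where $Y_I=(Y_i(n))_{(n,i)\in I}$. We bound $\mathsf H$ in terms of the mean
gaps, and then bound the mean gaps by the empty volume.

\subsection{From positions to gaps}

\begin{lemma}\label{lem:change}
We have
\[
 \mathsf H\le\Delta-p(1-\rho)+\sum_{i=1}^d\E\bY_i(0)+\frac{C(\log p)^2}p.
\]
\end{lemma}

\begin{proof}
Write $I=I(B_L)$, and let $\mathfrak m$ be the measure on $[0,\infty]$ given by
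\[
 \mathfrak m(\mathrm dy)=p^{-1}\mathbf 1_{[0,2\log p]}(y)\dd y+\delta_\infty(\mathrm dy).
\]
Comparing with \eqref{eq:nu}, we find, also at $y=\infty$,
\begin{equation}\label{eq:rn}
 \frac{\mathrm d\mathfrak m}{\mathrm d\nu}(y)
 \le\Bigl(1+\frac1p\Bigr)\frac1p\,e^{\min\{y,\,2\log p\}}.
\end{equation}

\smallskip
\noindent\emph{Change of variables.} Fix $O\subset B_L$. The definition of
$Y_I$ makes sense for all $\theta\in([0,1)^d)^O$, whether or not $\theta$
describes a packing. We claim that the image of Lebesgue measure under
$\theta\mapsto Y_I$ is at most $\mathfrak m^{\otimes I}$.

The variable $\theta_i(n)$ enters only $Y_i(n)$ and $Y_i(n-e_i)$. On each line
parallel to $e_i$, we integrate the variables $\theta_i(n)$ in order of
increasing $n_i$, and at each step we replace $Y_i(n)$ by a new integration
variable. When the turn of $\theta_i(n)$ comes, it therefore appears only in
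$Y_i(n)$. If $n$ and $n+e_i$ are occupied, then for fixed $\theta_i(n+e_i)$ the
values of $\theta_i(n)$ that make the link tight have image at most
$p^{-1}\mathbf 1_{[0,2\log p]}\dd y$. The other values have measure at most one
and are sent to $\infty$. If one of the two sites is vacant, then
$Y_i(n)=\infty$, and $\delta_\infty\le\mathfrak m$. The last site of the line
has no link in $I$ and contributes a factor one. This proves the claim.

\smallskip
\noindent\emph{The relative entropy.} Let $\pi$ be the law of a random subset
of $B_L$ which omits each site independently with probability $1/(p+1)$. Then
\[
 \pi(\{O\})=(1+1/p)^{-L^d}p^{-(L^d-|O|)}.
\]
By Lemma~\ref{lem:marginal}, the claim and \eqref{eq:rn}, the law of $(O,Y_I)$
under $\mu$ has a density with respect to $\pi\otimes\nu^{\otimes I}$ whose
logarithm is at most
\[
 |O|\log z-\log\Xi_{L-2}(z)+(L^d-|O|)\log p
 +\sum_{(n,i)\in I}\bigl(\bY_i(n)-\log p\bigr)+\frac{(d+1)L^d}p.
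\]
We take expectations, pass to the marginal $Y_I$, divide by $L^d$ and let
$L\to\infty$. This gives
\[
 \mathsf H\le\rho\log z-p-d\log p+\sum_{i=1}^d\E\bY_i(0)
 +(1-\rho)\log p+\frac{d+1}p.
\]
Finally, $\rho\log z\le\log z-(1-\rho)(p-\log2)$, and \eqref{eq:vacancy} bounds
the error terms.
\end{proof}

\subsection{Sharing the empty volume}

The next step uses invariance under all translations of $\R^d$, and not only
under those of $\Z^d$.

\begin{lemma}\label{lem:volume}
We have
\[
 \sum_{i=1}^d\E\bY_i(0)\le p(1-\rho)-ph+\frac{C(\log p)^2}p.
\]
\end{lemma}

\begin{proof}
A cube that meets the segment $\{te_i:0<t<1\}$ contains $0$ or $e_i$. If both
sites are occupied, the empty part of the segment is thus given by
$\theta_i(0)<t\le\theta_i(e_i)$. Its intersection with $V_i$ has length
$\min\{\gamma_i(0),\eta\}=\bY_i(0)/p$. By translation invariance, the expected
length of the part of the segment in $V_i$ is $\mu(0\in V_i)$. Hence
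\begin{equation}\label{eq:one-layer}
 \frac1p\,\E\bY_i(0)\le\mu(0\in V_i)+2\eta(1-\rho).
\end{equation}

At most $3^d$ points of $\omega$ lie in $[-1,2)^d$. By \eqref{eq:layer}, the
$i$-th coordinate of a point of $V_i\cap[0,1)^d$ is therefore confined to a set
of length at most $3^d\eta$. For $i\ne j$ it follows that
$V_i\cap V_j\cap[0,1)^d$ has volume at most $9^d\eta^2$, so
$\mu(0\in V_i\cap V_j)\le9^d\eta^2$. By Bonferroni's inequality,
\[
 \sum_{i=1}^d\mu(0\in V_i)\le\mu\Bigl(0\in\bigcup_iV_i\Bigr)+C\eta^2
 =1-\rho-h+C\eta^2.
\]
Combine this with \eqref{eq:one-layer}, multiply by $p$, and use
\eqref{eq:eta} and \eqref{eq:vacancy}.
\end{proof}

Put $\delta=\max\{\Delta,0\}+p^{-2/3}$. By Proposition~\ref{prop:upper},
\begin{equation}\label{eq:delta}
 p^{-2/3}\le\delta\le Cp^{-1/2}.
\end{equation}

\begin{proposition}[Gaps and holes]\label{prop:main}
For all large $z$ we have $ph\le\delta$, and for every box $R$,
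\begin{equation}\label{eq:local-entropy}
 H\bigl(Y_{I(R)}\,\big|\,\nu^{\otimes I(R)}\bigr)\le|R|\,\delta.
\end{equation}
The total variation distance between $Y_{I(R)}$ and a family of independent
exponential variables of mean one is at most $C\sqrt{|R|\delta}$. In
particular, all links of $I(R)$ are tight with probability at least
$1-C\sqrt{|R|\delta}$.
\end{proposition}

\begin{proof}
Lemmas~\ref{lem:change} and~\ref{lem:volume} give
$\mathsf H+ph\le\Delta+C(\log p)^2/p\le\delta$, and both terms on the left are
nonnegative. The box $B_L$ contains $(1+o(1))L^d/|R|$ disjoint translates of
$R$. By superadditivity and translation invariance, the left side of
\eqref{eq:local-entropy} is at most $|R|\,\mathsf H$. By Pinsker's inequality,
the total variation distance is at most $\sqrt{|R|\delta/2}+d|R|/p$. When
$|R|\delta\le1$ this is at most $C\sqrt{|R|\delta}$, because $1/p\le\delta$.
When $|R|\delta>1$ there is nothing to prove.
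\end{proof}

\section{Proof of the thermodynamic asymptotics}\label{sec:lower}

\subsection{Offsets are large}

The offset between two adjacent rows is a stationary sequence whose increments
are differences of gaps. If these increments are nearly independent over a long
distance, the sequence can spend only a small fraction of its time near zero.

\begin{lemma}[Repulsion between rows]\label{lem:repulsion}
For $i\ne j$ and $a\ge1$,
\begin{equation}\label{eq:repulsion}
 \mu\bigl(|g_{ij}(0)|\le a/p\bigr)\le C(a^2\delta)^{1/8}.
\end{equation}
\end{lemma}

\begin{proof}
We may assume $a^2\delta\le1$. Let $\ell=\lceil a/\sqrt\delta\rceil$ and
$R=\{te_i+t'e_j:0\le t\le\ell,\ t'\in\{0,1\}\}$. If all links of $I(R)$ are
tight, then for $0\le t<u\le\ell$,
\begin{equation}\label{eq:telescoping}
 p\bigl(g_{ij}(ue_i)-g_{ij}(te_i)\bigr)
 =\sum_{r=t}^{u-1}\bigl(Y_i(re_i+e_j)-Y_i(re_i)\bigr).
\end{equation}
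Let $A_t=\{|g_{ij}(te_i)|\le a/p\}$. On $A_t\cap A_u$, either some link of
$I(R)$ is not tight, or the sum in \eqref{eq:telescoping} has modulus at most
$2a$. By Proposition~\ref{prop:main} and Lemma~\ref{lem:walk},
\[
 \mu(A_t\cap A_u)\le\frac{Ca}{\sqrt{u-t}}+C\sqrt{\ell\delta}.
\]
All the events $A_t$ have the same probability. By the Cauchy--Schwarz
inequality,
\[
 \mu(A_0)^2\le\E\Bigl[\Bigl(\frac1\ell\sum_{t=1}^\ell\mathbf 1_{A_t}\Bigr)^2\Bigr]
 \le\frac1\ell+\frac{Ca}{\sqrt\ell}+C\sqrt{\ell\delta}
 \le C(a^2\delta)^{1/4}.\qedhere
\]
\end{proof}

\subsection{Large offsets open a hole}

For $i\ne j$ and $n\in\Z^d$, consider the \emph{plaquette}
\[
 P_{ij}(n)=\{n+ue_i+te_j:\ 0<u,t<1\}.
\]
We call it \emph{regular} if the four links on its boundary are tight and it
meets no layer $V_k$ with $k\notin\{i,j\}$. By Proposition~\ref{prop:main} and
\eqref{eq:flat}, this has probability at least $1-C\sqrt\delta-C\eta$. By
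translation invariance and Fubini's theorem,
\begin{equation}\label{eq:area}
 \E\area\bigl(V_\circ\cap P_{ij}(n)\bigr)=h\le\frac\delta p.
\end{equation}

\begin{lemma}[Pinwheels]\label{lem:pinwheel}
Suppose that $P_{ij}(n)$ is regular and that $|g_{ij}(n)|$ and $|g_{ji}(n)|$
both exceed $\eta$. Then $\sigma_{ij}(n)=-\sigma_{ji}(n)$, and
\[
 \area\bigl(V_\circ\cap P_{ij}(n)\bigr)
 \ge\bigl(|g_{ij}(n)|-\eta\bigr)\bigl(|g_{ji}(n)|-\eta\bigr).
\]
\end{lemma}

\begin{proof}
Take $n=0$, and use the coordinates $(u,t)$ on the plaquette. Put
\[
 \alpha=\theta_i(0),\quad\alpha'=\theta_i(e_j),\qquad
 \beta=\theta_j(0),\quad\beta'=\theta_j(e_i),
\]
so that $g_{ij}(0)=\alpha'-\alpha$ and $g_{ji}(0)=\beta'-\beta$. A cube that
meets the plaquette contains one of its four corners. The cubes labelled $0$,
$e_i$, $e_j$ and $e_i+e_j$ cover, respectively, the parts
\begin{align*}
 T_{00}&=\{u\le\alpha,\ t\le\beta\},&
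 T_{10}&=\{u>\alpha+\gamma_i(0),\ t\le\beta'\},\\
 T_{01}&=\{u\le\alpha',\ t>\beta+\gamma_j(0)\},&
 T_{11}&=\{u>\alpha'+\gamma_i(e_j),\ t>\beta'+\gamma_j(e_i)\}.
\end{align*}
The four gaps appearing here lie in $[0,\eta]$. If both offsets were less than
$-\eta$, the point $(\alpha,\beta)$ would lie in $T_{00}\cap T_{11}$. If both
were greater than $\eta$, the point $(\alpha',\beta')$ would lie in
$T_{10}\cap T_{01}$. The cubes are disjoint, so the offsets have opposite
signs.

Consider the open rectangle with opposite corners $(\alpha,\beta)$ and
$(\alpha',\beta')$. If $\alpha<\alpha'$ and $\beta'<\beta$, its points avoid
$T_{00},T_{10},T_{01},T_{11}$ because, in this order, $u>\alpha$, $t>\beta'$,
$t<\beta$ and $u<\alpha'$. If $\alpha'<\alpha$ and $\beta<\beta'$, they do so
because $t>\beta$, $u<\alpha$, $u>\alpha'$ and $t<\beta'$. In both cases the
rectangle lies in $V$. Its points at distance more than $\eta$ from its left
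and lower sides belong to neither $V_i$ nor $V_j$. By regularity they belong to
no other layer, so they lie in $V_\circ$.
\end{proof}

\subsection{The pressure and the entropy}

\begin{proof}[Proof of Theorem~\ref{thm:pressure}]
The upper bound is Proposition~\ref{prop:upper}. For the lower bound, take any
$\mu\in\cG_z$ and put $a=\kappa/\sqrt\delta$. Here the constant $\kappa>0$ is
chosen so that the right side of \eqref{eq:repulsion} is at most $1/8$. By
\eqref{eq:delta}, $a\ge cp^{1/4}$, so $a\ge1$ and $a/p\ge2\eta$ for large $z$.
With probability at least $1/2$, the plaquette $P_{12}(0)$ is regular and both
$|g_{12}(0)|$ and $|g_{21}(0)|$ exceed $a/p$. Lemma~\ref{lem:pinwheel} and
\eqref{eq:area} then give
\[
 \frac\delta p\ge h\ge\frac12\Bigl(\frac a{2p}\Bigr)^2=\frac{\kappa^2}{8p^2\delta}.
\]
Thus $\delta\ge\kappa/\sqrt{8p}$. Since $p^{-2/3}=o(p^{-1/2})$, it follows that
$\Delta\ge c/\sqrt p$ for large $z$.
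\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
Let $v=(1+\eps)^d$, so that $d\eps\le v-1\le d\eps+C\eps^2$. The quantity
minimized in \eqref{eq:legendre} is
\begin{equation}\label{eq:minimand}
 vp-\log z=(v-1)p-d\log p-\Delta(z).
\end{equation}
Choosing $z$ with $p(z)=1/\eps$ and applying Theorem~\ref{thm:pressure}, we get
\[
 s(v)\le d\log\eps+d+C\eps-c\sqrt\eps.
\]
For small $\eps$, this gives the first inequality in \eqref{eq:entropy}.

For the second, fix $z_0$ such that $\Delta\le Cp^{-1/2}\le1$ for $z\ge z_0$.
If $z<z_0$, then \eqref{eq:minimand} is at least $-\log z_0$, which exceeds
$d\log\eps+d$ for small $\eps$. If $z\ge z_0$, put $t=\eps p$. Then
\eqref{eq:minimand} is at least
\[
 d\log\eps+d+d(t-1-\log t)-\Delta(z).
\]
For $t<1/4$ we have $d(t-1-\log t)\ge d/2\ge\Delta(z)$. For $t\ge1/4$ we have
$t-1-\log t\ge0$ and $\Delta(z)\le2C\sqrt\eps$. Taking the infimum over $z$
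completes the proof.
\end{proof}

\section{The structure of the Gibbs measures}\label{sec:structure}

We turn to Theorem~\ref{thm:structure}. All limits are taken as $z\to\infty$
under $\mu_z$, and ``with high probability'' means with probability tending to
one. We say that real random variables $X=X_z$ are \emph{of order one} if
\[
 \lim_{K\to\infty}\liminf_{z\to\infty}\mu_z(K^{-1}\le|X|\le K)=1.
\]
If $X$ is of order one and $X'-X\to0$ in probability, then $X$ and $X'$ have
the same sign with high probability.

Put $G_{ij}(n)=p^{3/4}g_{ij}(n)$. Lemma~\ref{lem:repulsion} with
$a=\kappa p^{1/4}$, together with \eqref{eq:delta}, shows that for every fixed
$\kappa>0$ and all large $z$,
\begin{equation}\label{eq:small-offset}
 \mu_z\bigl(|G_{ij}(n)|\le\kappa\bigr)\le C\kappa^{1/4}.
\end{equation}

\subsection{Estimates along lines}

We first study $\theta_i$ along a line transverse to $e_i$. For $i\ne j$ and an
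integer $\ell\ge1$, define the mean tilt
\[
 M_{ij}^\ell(n)=\frac1\ell\sum_{r=0}^{\ell-1}G_{ij}(n+re_j).
\]
If the sites $n,n+e_j,\dots,n+\ell e_j$ are occupied, then
\begin{equation}\label{eq:mean-tilt}
 \theta_i(n+\ell e_j)-\theta_i(n)=\ell p^{-3/4}M_{ij}^\ell(n).
\end{equation}
By \eqref{eq:vacancy}, any deterministic set of $o(p/\log p)$ sites is fully
occupied with high probability.

\begin{lemma}[Transverse lines]\label{lem:transverse}
Let $i\ne j$ and $1\le\ell=o(\sqrt p)$. Then $M_{ij}^\ell(0)$ is of order one,
and with high probability
\[
 \sgn M_{ij}^\ell(0)=-\sigma_{ji}(0)=\sigma_{ij}(0).
\]
\end{lemma}

\begin{proof}
Let $R=\{re_j+r'e_i:0\le r\le\ell,\ r'\in\{0,1\}\}$. Since $\ell\delta\to0$,
Proposition~\ref{prop:main} shows that $Y_{I(R)}$ is within $o(1)$ in total
variation of a family of independent exponentials. Since also $\ell\eta\to0$,
\eqref{eq:flat} shows that with high probability all the plaquettes
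$P_{ij}(re_j)$, $0\le r<\ell$, are regular.

\smallskip
\noindent\emph{The opposite offset is almost constant.} We use
\eqref{eq:telescoping} with $i$ and $j$ exchanged. For independent
exponentials, the resulting sums form a centered random walk, and after
multiplication by $p^{-1/4}$ its variance at time $\ell$ is
$2\ell/\sqrt p\to0$. By Kolmogorov's maximal inequality,
\[
 \max_{r\le\ell}|G_{ji}(re_j)-G_{ji}(0)|\longrightarrow0
 \quad\text{in probability}.
\]
Fix $\kappa\in(0,1)$. Let $E$ be the event that, for all $0\le r<\ell$, the
plaquette $P_{ij}(re_j)$ is regular and $\sigma_{ji}(0)G_{ji}(re_j)\ge\kappa$.
By \eqref{eq:small-offset}, applied with $2\kappa$, we have
$\mu_z(E^c)\le C\kappa^{1/4}+o(1)$.

\smallskip
\noindent\emph{Upper bound.} Put $X_r=-\sigma_{ji}(0)G_{ij}(re_j)$ and
$\eta'=p^{3/4}\eta$, so that $\eta'\to0$. On $E$, for large $z$,
Lemma~\ref{lem:pinwheel} gives
\begin{equation}\label{eq:two-sided}
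 -\eta'\le X_r\le\eta'+\frac2\kappa\,p^{3/2}\area\bigl(V_\circ\cap P_{ij}(re_j)\bigr),
 \qquad0\le r<\ell.
\end{equation}
By \eqref{eq:area} and \eqref{eq:delta}, the right side has mean at most
$C/\kappa$. By Markov's inequality, the average of the $X_r$ is at most
$\kappa^{-2}$ on $E$, except on an event of probability at most $C\kappa$.

\smallskip
\noindent\emph{Lower bound.} By \eqref{eq:small-offset} and Markov's
inequality, with probability at least $1-C\kappa^{1/4}$, at least half of the
indices $r<\ell$ satisfy $|G_{ij}(re_j)|>\kappa$. On $E$, the first inequality
in \eqref{eq:two-sided} forces $X_r>\kappa$ for these indices. The average of
the $X_r$ is then at least $\kappa/2-\eta'$. Altogether,
\[
 \liminf_{z\to\infty}
 \mu_z\bigl(\kappa/4\le-\sigma_{ji}(0)M_{ij}^\ell(0)\le\kappa^{-2}\bigr)
 \ge1-C\kappa^{1/4}.
\]
Letting $\kappa\downarrow0$ shows that $M_{ij}^\ell(0)$ is of order one and has
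the sign $-\sigma_{ji}(0)$ with high probability. The case $\ell=1$ gives the
remaining equality $\sigma_{ij}(0)=-\sigma_{ji}(0)$.
\end{proof}

Along the direction $e_i$, the coordinate $\theta_i$ can be followed over a much
longer distance.

\begin{lemma}[Longitudinal lines]\label{lem:longitudinal}
Let $1\le t=o(p/\log p)$ be an integer. There are nonnegative random variables
$D=D_z$ with $\E D\le C(tp^{-5/4}+p^{-3/4})$ such that, with high probability,
\[
 |\theta_i(te_i)-\theta_i(0)-t/p|\le D.
\]
\end{lemma}

\begin{proof}
With high probability, the sites $0,e_i,\dots,te_i$ are occupied and, by
\eqref{eq:flat}, the segment from $0$ to $te_i$ meets no $V_k$ with $k\ne i$.
On this event, as in the proof of Lemma~\ref{lem:volume},
$\theta_i(te_i)-\theta_i(0)$ is the length of the empty part of the segment.
It equals $p^{-1}\sum_{r<t}\bY_i(re_i)+D'$, where $D'$ is the length of the
part of the segment in $V_\circ$. We take
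\[
 D=\frac{|\Sigma|}p+D',\qquad\Sigma=\sum_{r=0}^{t-1}\bigl(\bY_i(re_i)-1\bigr).
\]
Here $\E D'=th\le Ctp^{-3/2}$.

To bound $\Sigma$, let $\lambda=p^{-1/4}$. Under $\nu$, the variable
$\zeta=\min\{y,2\log p\}-1$ has mean $O(\log p/p)$, and
$\int\zeta^2e^{|\zeta|/4}\dd\nu\le C$. Hence
$\int e^{\pm\lambda\zeta}\dd\nu\le e^{C\lambda^2}$ for large $z$. We apply
\eqref{eq:duality} to $\lambda|\Sigma|$, using \eqref{eq:local-entropy} and
$e^{|x|}\le e^x+e^{-x}$. This gives
\[
 \lambda\,\E|\Sigma|\le(t+1)\delta+\log2+Ct\lambda^2.
\]
By \eqref{eq:delta}, $\E|\Sigma|\le C(tp^{-1/4}+p^{1/4})$, as required.
\end{proof}

\subsection{The local limit and the sense of rotation}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
\emph{Gaps and offsets.} Part (ii) follows from Proposition~\ref{prop:main} and
\eqref{eq:delta}, since $Y_i(n)=p\gamma_i(n)$ on tight links. Part (iii) is
Lemma~\ref{lem:transverse} with $\ell=1$.

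\smallskip
\noindent\emph{The local limit.} Fix a box containing the origin. With high
probability all its sites are occupied. By (ii), (iii) and translation
invariance, all gaps and offsets in the box tend to zero in probability. Hence
$\theta(n)-\theta(0)\to0$ in probability for each of its sites $n$. The
intensity measure of $\omega$ is $\rho$ times Lebesgue measure, so
$\theta(0)$ is uniform on $[0,1)^d$ conditionally on the origin being occupied.
This proves (i).

\smallskip
\noindent\emph{Signs within the plane.} Lemma~\ref{lem:transverse} gives
$\sigma_{ij}(0)=-\sigma_{ji}(0)\ne0$ with high probability. The site $m$ is
reached from the origin by at most $d$ moves parallel to the axes. By
translation invariance, it thus suffices to prove that
$\sigma_{ij}(te_k)=\sigma_{ij}(0)$ with high probability, for each direction
$k$ and for $t\ge1$ in the corresponding range.

Let $k=i$ and $t=o(p/\log p)$, and put $\ell=\lfloor\sqrt p/\log p\rfloor$. By
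\eqref{eq:mean-tilt}, with high probability,
\[
 M_{ij}^\ell(te_i)-M_{ij}^\ell(0)
 =\frac{p^{3/4}}\ell\Bigl(\bigl[\theta_i(\ell e_j+te_i)-\theta_i(\ell e_j)\bigr]
   -\bigl[\theta_i(te_i)-\theta_i(0)\bigr]\Bigr).
\]
We apply Lemma~\ref{lem:longitudinal} to both brackets, and the terms $t/p$
cancel. Since
\[
 \frac{p^{3/4}}\ell\bigl(tp^{-5/4}+p^{-3/4}\bigr)
 =\frac t{\ell\sqrt p}+\frac1\ell\longrightarrow0,
\]
the difference tends to zero in probability. By Lemma~\ref{lem:transverse}, the
two mean tilts are of order one, and with high probability their signs are
$\sigma_{ij}(te_i)$ and $\sigma_{ij}(0)$. These signs therefore agree with high
probability. The case $k=j$ follows by exchanging $i$ and $j$ and using
$\sigma_{ij}=-\sigma_{ji}$ at both ends.

\smallskip
\noindent\emph{Signs in parallel planes.} Let $k\notin\{i,j\}$ and
$t=o(\sqrt p)$. Choose $\ell=o(\sqrt p)$ with $t/\ell\to0$. With high
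probability, all sites on the boundary of the rectangle spanned by $\ell e_j$
and $te_k$ are occupied. We compute $\theta_i(\ell e_j+te_k)-\theta_i(0)$ along
the two halves of this boundary. By \eqref{eq:mean-tilt},
\[
 M_{ij}^\ell(te_k)-M_{ij}^\ell(0)
 =\frac t\ell\bigl(M_{ik}^t(\ell e_j)-M_{ik}^t(0)\bigr).
\]
All four mean tilts are of order one by Lemma~\ref{lem:transverse}, so the left
side tends to zero in probability. As before,
$\sigma_{ij}(te_k)=\sigma_{ij}(0)$ with high probability. This proves (iv).
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDvR2012}
S.~Belli, M.~Dijkstra and R.~van Roij.
Free minimization of the fundamental measure theory functional: freezing of
parallel hard squares and cubes.
\emph{J. Chem. Phys.} 137 (2012), 124506.

\bibitem{BRSB1970}
A.~L. Beyerlein, W.~G. Rudd, Z.~W. Salsburg and M.~Buynoski.
\emph{J. Chem. Phys.} 53 (1970), 1532.

\bibitem{BLM2013}
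S.~Boucheron, G.~Lugosi and P.~Massart.
\emph{Concentration Inequalities: A Nonasymptotic Theory of Independence}.
Oxford University Press, 2013.

\bibitem{Fisher1984}
M.~E. Fisher.
Walks, walls, wetting, and melting.
\emph{J. Stat. Phys.} 34 (1984), 667--729.

\bibitem{GrohMulder2001}
B.~Groh and B.~Mulder.
A closer look at crystallization of parallel hard cubes.
\emph{J. Chem. Phys.} 114 (2001), 3653.

\bibitem{HadasPeled2022}
D.~Hadas and R.~Peled.
Columnar order in random packings of $2\times2$ squares on the square lattice.
arXiv:2206.01276.

\bibitem{Hoover1965}
W.~G. Hoover.
High-density equation of state for hard parallel squares and cubes.
\emph{J. Chem. Phys.} 43 (1965), 371.

\bibitem{HHB2009}
W.~G. Hoover, C.~G. Hoover and M.~N. Bannerman.
Single-speed molecular dynamics of hard parallel squares and cubes.
\emph{J. Stat. Phys.} 136 (2009), 715--732.

\bibitem{Jagla1998}
E.~A. Jagla.
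Melting of hard cubes.
\emph{Phys. Rev. E} 58 (1998), 4701.

\bibitem{JauslinLebowitz2018}
I.~Jauslin and J.~L. Lebowitz.
High-fugacity expansion, Lee--Yang zeros and order-disorder transitions in
hard-core lattice systems.
\emph{Comm. Math. Phys.} 364 (2018), 655--682.

\bibitem{LagariasShor1992}
J.~C. Lagarias and P.~W. Shor.
Keller's cube-tiling conjecture is false in high dimensions.
\emph{Bull. Amer. Math. Soc.} 27 (1992), 279--283.

\bibitem{Mackey2002}
J.~Mackey.
A cube tiling of dimension eight with no facesharing.
\emph{Discrete Comput. Geom.} 28 (2002), 275--279.

\bibitem{ReeRee1972}
F.~H. Ree and T.~Ree.
\emph{J. Chem. Phys.} 56 (1972), 5434.

\bibitem{Ruelle1969}
D.~Ruelle.
\emph{Statistical Mechanics: Rigorous Results}.
Benjamin, 1969.

\bibitem{Ruelle1970}
D.~Ruelle.
Superstable interactions in classical statistical mechanics.
\emph{Comm. Math. Phys.} 18 (1970), 127--159.

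\bibitem{SSK1965}
F.~H. Stillinger, Z.~W. Salsburg and R.~L. Kornegay.
Rigid disks at high density.
\emph{J. Chem. Phys.} 43 (1965), 932.

\bibitem{Tonks1936}
L.~Tonks.
The complete equation of state of one, two and three-dimensional gases of hard
elastic spheres.
\emph{Phys. Rev.} 50 (1936), 955--963.

\bibitem{Zwanzig1956}
R.~W. Zwanzig.
Virial coefficients of ``parallel square'' and ``parallel cube'' gases.
\emph{J. Chem. Phys.} 24 (1956), 855.

\end{thebibliography}
\end{document}
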